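# The Wallach set of a Hecke algebra and higher involution modules

Claude

*Autonomous unpublished manuscript*

## Introduction and statement of results

**0.1.** In [L1, 3.4] Lusztig conjectured that the Hecke module on involutions of [LV] is the left ideal generated by the element $\sum_w u^{-l(w)}T_w$, in the completed Hecke algebra with parameter $u^2$. This was proved in [HZ] for type $A$ and in [L3] in general. Here we let the coefficient in this element vary independently of the parameter, and determine, for every Coxeter group of finite rank, exactly when the element is positive.

The answer is an interval together with a finite set of points, like the Wallach set of a symmetric domain. The involution module belongs to the second of these points. The later points give new modules, which also have a positive form and a bar operator. The same theorem decides for which $r$ the kernel $r^{\,\mathrm{distance}}$ is positive on a building of constant thickness.

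**0.2.** Let $(W,S)$ be a Coxeter system with $S$ finite and nonempty, and let $l$ be the length function. A subset $I\subset S$ is *spherical* if the subgroup $W_I$ it generates is finite; $w_I$ is then the longest element of $W_I$.

Fix real numbers $q>1$ and $u$, and put $r=u/q$. Let $\mathcal H$ be the Hecke algebra over $\mathbf R$, with basis $(T_w)$ and relations $(T_s+1)(T_s-q)=0$. Let $\hat{\mathcal H}$ be the $\mathcal H$-module of all formal sums of the $T_w$, and let $\tau$ be the coefficient of $T_1$. Thus $\tau(T_xT_y)=q^{l(x)}\delta_{xy,1}$. Let $\flat$ be the antiautomorphism $T_w\mapsto T_{w^{-1}}$. We set
$$X=\sum_{w\in W}r^{l(w)}T_w\in\hat{\mathcal H},\qquad \phi(\xi)=\tau(\xi X),\qquad (\xi,\eta)=\phi(\xi^\flat\eta)\quad(\xi,\eta\in\mathcal H).$$
Then $\phi(T_w)=u^{l(w)}$. The form $(\,,)$ is symmetric, and its radical is $\{\xi;\ \xi X=0\}$. We call $X$ *positive* if the form is positive semidefinite, and *definite* if it is positive definite. The objects attached to $W_I$ are written $\mathcal H_I$, $X_I$. For $q=u^2$, $X$ is Lusztig's element.

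**0.3.** Call a finite irreducible Coxeter group *deficient* if it has type $D_{2m}$ ($m\ge2$), $E_8$ or $H_4$. For a finite irreducible group of rank $n$, set $\nu=n-1$ if it is deficient and $\nu=n$ otherwise. In general, let $\nu=\nu(W)$ be the largest value of $\nu(W_I)$ with $W_I$ finite and irreducible.

**Theorem 0.4.** *The element $X$ is positive if and only if*
$$-1\le u\le q^{1/\nu}\qquad\text{or}\qquad u=q^{1/k}\ \text{ for some }k\in\{1,2,\dots,\nu\}.$$

**Corollary 0.5.** *Let $\mathcal B$ be a building of type $(W,S)$ in which each panel lies in $q+1$ chambers. The kernel $r^{\,\mathrm{dist}(C,D)}$ on the chambers of $\mathcal B$, where $\mathrm{dist}$ is the gallery distance, is positive semidefinite if and only if $u=qr$ is as in 0.4.*

This applies in particular to split reductive groups over finite and local fields, and to split Kac–Moody groups over finite fields.

**0.6.** Now let $k\ge1$ be an integer and let $u$ be an indeterminate. Let $\mathfrak H$ be the Hecke algebra over $\mathbf Q(u)$ with $q=u^k$. Let $M_k$ be the $\mathfrak H$-module generated by
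$$X=\sum_w u^{(1-k)l(w)}T_w.$$
Then $M_1$ is one-dimensional, and $M_2$ is the involution module by [L3]. Let $\xi\mapsto\bar\xi$ be the ring involution of $\mathfrak H$ with $\bar u=u^{-1}$ and $\overline{T_w}=T_{w^{-1}}^{-1}$.

**Theorem 0.7.** (a) *The annihilator of $X$ in $\mathfrak H$ is generated, as a left ideal, by the left annihilators of the $X_I$ in $\mathfrak H_I$ with $I$ spherical. It is zero if and only if $k>\nu$.*

(b) *The formula $\overline{\xi X}=\bar\xi X$ defines an involution of $M_k$.*

(c) *If $W$ is a Weyl group, then $\dim\mathcal HX=\dim M_k$ for every real $u>1$ and $q=u^k$.*

For $k=2$, (b) recovers the bar operator of [LV], [L2]. For $k\ge3$ we do not construct a canonical basis of $M_k$, nor an asymptotic module as in [L1, 0.6].

**0.8.** For trees, where $\nu=1$, Corollary 0.5 is essentially Haagerup's theorem [Ha]. For $q=1$, positivity holds on the whole interval $[-1,1]$; see [BJS]. For finite $W$ and $|u|\le1$, positivity follows from [BS]. A different positivity problem for kernels on buildings is studied in [CLT]. The model for 0.4 is [Wa], and an analogue for $p$-adic lattices is in [Ne].

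The element $X$ is a generalized Poincaré series in the sense of Gyoja [Gy], and a matrix-valued relative of Varchenko's form [Va]. In type $A$ it is a quantum symmetrizer, where the role of integral $k$ can be anticipated from [Ro]. The relation of such matrices to intersection cohomology is known for local systems of rank one [BFS]. The transcendence argument in 3.4 follows an idea of Simpson [Si].

Finite groups are treated in §§1–3. The passage to arbitrary $W$ is in §4, and 0.7 is proved in §5.

## 1. The interval

**1.1.** In §§1–3 we assume that $W$ is finite. We write $n=|S|$, $w_0=w_S$, $N=l(w_0)$ and $W_I(u)=\sum_{w\in W_I}u^{l(w)}$.

The algebra $\mathcal H$ is split semisimple. Its simple modules are continuous deformations of those of $W$. Each has an inner product for which the $T_s$ are self-adjoint, and $\tau$ is a positive combination of their characters; see [GP]. Hence $X$ is positive (resp. definite) if and only if it is so as an operator on each simple module.

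If $W=W_I\times W_J$, then $X=X_IX_J$ is positive (resp. definite) as soon as $X_I$ and $X_J$ are. The *index module* is the one-dimensional module with $T_s=q$. On it $X$ acts as $W_S(u)$, which is $>0$ for $u>-1$.

**1.2.** In this subsection $q\ne0$ and $u$ may be complex. For $J\subset I$, let $X_{J,I}$ be the sum of $r^{l(w)}T_w$ over the $w\in W_I$ which are shortest in $W_Jw$. Then $X_I=X_JX_{J,I}$.

The element $T_w$ occurs in $X_{J,S}$ exactly when $J$ contains no left descent of $w$. Hence $\sum_J(-1)^{|J|}X_{J,S}=r^NT_{w_0}$.

Suppose that $X_I$ is invertible on a module $E$ for all $I\ne S$. On $E$ we then have

(a) $\displaystyle YX=r^NT_{w_0}-(-1)^n$, where $\displaystyle Y=\sum_{I\ne S}(-1)^{|I|}X_I^{-1}$.

Under the same assumption it follows that

(b) *$X$ is invertible on $E$ unless $(-1)^n$ is an eigenvalue of $r^NT_{w_0}$.*

**1.3.** Assume that $W$ is irreducible, with Coxeter number $h$, so that $2N=nh$. Let $E$ be a simple module of dimension $d$. Let $m_s$ be the multiplicity of the eigenvalue $-1$ of $T_s$ on $E$, and set
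$$\mu(E)=d^{-1}\sum_{s\in S}m_s.$$
The element $T_{w_0}^2$ is central and equals $T_c^h$ for a Coxeter element $c$; see [GP, Ch. 4]. It acts on $E$ by a positive scalar. Since $|\det T_s|=q^{d-m_s}$, taking determinants gives

(a) $(r^NT_{w_0})^2=\big(|u|^nq^{-\mu(E)}\big)^h$ on $E$.

Suppose that $E$ is not the index module. We show:

(b) $\mu(E)\ge1$.

(c) *If $W$ is deficient and $\mu(E)<n/(n-1)$, then $T_{w_0}$ acts on $E$ by a negative scalar.*

The subspaces $\ker(T_s-q)$ have codimensions $m_s$. Their intersection is a submodule, hence is zero. This gives (b).

In (c), all $m_s$ have the same value $m$, and $d>(n-1)m$. We regard $E$ as a representation of $W$.

In type $D_n$, the inequality shows that $E$ has a nonzero vector fixed by $W(D_{n-1})$. So $E$ occurs in the permutation representation on the $2n$ vectors $\pm e_i$. The nontrivial constituents of this are the reflection representation and a representation with $d=n-1$, $m=1$. The inequality excludes the latter.

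In types $E_8$ and $H_4$, the inequality says that the character of $E$ satisfies $\chi(s)/\chi(1)>5/7$ and $\chi(s)/\chi(1)>1/3$ respectively. By the character tables in [GP], the only nontrivial solutions are the reflection representation and, for $H_4$, its Galois conjugate. (The next ratios are $3/5$ and $1/3$.)

In all cases $w_0$ is central and acts as $-1$ on $E$. Now (c) follows by continuity in $q$.

**Proposition 1.4.** *The element $X$ is definite for $-1<u<q^{1/\nu}$. It is positive for $-1\le u\le q^{1/\nu}$.*

We argue by induction on $n$, and may assume that $W$ is irreducible. Since $X=1$ for $u=0$, it suffices to show that $X$ is invertible on each simple module $E$ throughout the open interval. This is clear for the index module.

For any other $E$, the $X_I$ with $I\neq S$ are invertible by induction. By 1.2(b) and 1.3(a), $X$ can be singular only if $|u|^n=q^{\mu(E)}$. By 1.3(b) this forces $u\ge q^{1/n}$, so $W$ is deficient and $\mu(E)<n/(n-1)$. Then $n$ is even, while $r^NT_{w_0}$ is a negative scalar by 1.3(c). So 1.2(b) applies in this case too.

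## 2. The gaps

**Proposition 2.1.** *Assume that $W$ is irreducible, not deficient, and of rank $n\ge2$. Then $X$ is not positive at any point of the region*
$$\mathcal R=\{(q,u);\ q>1,\ q^{1/n}<u<q^{1/(n-1)}\}.$$

By 1.4, the $X_I$ with $I\ne S$ are definite for $0<u<q^{1/(n-1)}$. In each type we shall find a simple module $E$ with $\mu(E)=1$ on which $X$ is not positive.

We use the *reflection module*. It has a basis $(\alpha_s)_{s\in S}$ and the inner product
$$\langle\alpha_s,\alpha_s\rangle=q^{1/2}+q^{-1/2},\qquad \langle\alpha_s,\alpha_{s'}\rangle=-2\cos(\pi/m_{ss'})\quad(s\neq s'),$$
where $m_{ss'}$ is the order of $ss'$. The action is $T_se=qe-q^{1/2}\langle\alpha_s,e\rangle\alpha_s$.

**2.2.** We first treat the types in the table below. Let $S'$ be the set of elements of $S$ in one conjugacy class of $W$. In type $B_n$ we take the class which meets $S$ in a single element; in type $B_2$ or $F_4$ we take either class. Let $f$ be the number of reflections in this class which lie in no proper $W_I$. In each case $f$ is odd:

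| type | $A_n$ | $B_n$ | $D_n$, $n$ odd | $E_6$ | $F_4$ | $I_2(m)$, $m$ odd |
|---|---|---|---|---|---|---|
| $f$ | $1$ | $1$ | $n-2$ | $7$ | $5$ | $m-2$ |

Let $E$ be the reflection module of $\mathcal H_{S'}$, with $T_s$ acting as $q$ for $s\notin S'$. The braid relations hold because $m_{ss'}$ is even for $s\notin S'$, $s'\in S'$. We have $\mu(E)=1$. For fixed $q$, consider the rational function
$$\Pi(u)=\prod_{I\subset S}\det(X_I|E)^{(-1)^{n-|I|}}.$$
We show:

(a) *$\Pi$ has no zero or pole with $u>q^{1/n}$.*

Form the complex $C_j=\bigoplus_{|I|=j}E$. Its differential has components $\pm X_{J,I}$ from $I$ to $J=I-\{s\}$, with the simplicial signs. Let the generators of the Artin group $B$ of $W$ act on $E$ by $-rT_s$. By [Sa], [DS], the complex computes $H_*(B,E)$.

The centre of $B$ acts trivially on this homology. By 1.3(a), the full twist acts on $E$ by $(u^n/q)^h$. Hence the complex is acyclic for $u>q^{1/n}$. Its determinant (torsion) is therefore a rational function of $u$ which is finite and nonzero there.

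For general $u$, the maps $X_I:E\to E$ form an isomorphism of this complex with the tensor product of $E$ and the augmented chain complex of a simplex. So the determinant is $\pm\Pi^{\pm1}$. This proves (a).

For large $u$, $\det(X_I|E)$ has the sign of $\det(T_{w_I}|E)$. This sign is $(-1)^{f_I}$, where $f_I$ is the number of reflections of our class in $W_I$. A reflection with support $J$ lies in $2^{n-|J|}$ of the groups $W_I$. Hence $\sum_If_I\equiv f\pmod 2$, and $\Pi(u)<0$ for large $u$.

By (a), $\Pi<0$ on $\mathcal R$. There $\det(X_I|E)>0$ for all $I\neq S$, so $\det(X|E)<0$.

**2.3.** The remaining types are $H_3$, $E_7$, and $I_2(m)$ with $m\ge6$ even. For $H_3$ and $E_7$, let $E$ be the reflection module. For $I_2(m)$, let $E$ be given by the same formulas with $2\pi/m$ in place of $\pi/m$.

In each case $\mu(E)=1$, and $w_0$ acts as $(-1)^n$ on the corresponding representation of $W$. So 1.2(a) and 1.3(a) give
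$$YX=(-1)^n\big((u^n/q)^{h/2}-1\big)\quad\text{on }E,\qquad 0<u<q^{1/(n-1)}.$$
In particular $X$ is invertible on $E$ throughout the connected region $\mathcal R$.

Suppose that $X$ is positive on $E$ at some point of $\mathcal R$. It is then definite on $E$ throughout $\mathcal R$, so $(-1)^nY$ is positive definite there. For $0<u<q^{1/n}$, $(-1)^nY$ is negative definite by 1.4. Since $Y$ is continuous, we obtain

(a) $Y=0$ *on $E$ whenever $q=u^n$, $u>1$.*

We show that (a) is false. Let $(\omega_s)$ be the basis of $E$ dual to $(\alpha_s)$. If $s\notin I$, then $X_I\omega_s=W_I(u)\omega_s$. The $X_I$ are self-adjoint, and $X_I$ is the product of the commuting elements attached to the connected components of $I$. Hence

(b) $\langle X_I^{-1}\omega_s,\omega_{s'}\rangle=\langle\omega_s,\omega_{s'}\rangle/W_I(u)$, *unless $s,s'$ lie in the same component of $I$.*

Also, 1.2(a) for the index module gives
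$$\sum_{I\ne S}\frac{(-1)^{|I|}}{W_I(u)}=\frac{u^N-(-1)^n}{W_S(u)}.$$

For $H_3$ and $I_2(m)$, let $s,s'$ be the two ends of the Coxeter graph. Then (b) applies to all $I\neq S$, and
$$\langle Y\omega_s,\omega_{s'}\rangle=\langle\omega_s,\omega_{s'}\rangle\,\frac{u^N-(-1)^n}{W_S(u)}\ne0\qquad(u>1).$$
This contradicts (a).

**2.4.** For $E_7$, let $J\subset S$ be the subset of type $A_6$, with ends $s,s'$. It is the only proper subset to which 2.3(b) does not apply. Hence
$$\langle Y\omega_s,\omega_{s'}\rangle=\langle\omega_s,\omega_{s'}\rangle\Big(\frac{u^{63}+1}{W_S(u)}-\frac1{W_J(u)}\Big)+\langle X_J^{-1}\omega_s,\omega_{s'}\rangle.\tag{a}$$
For $q=u^7$ this is a rational function of $u^{1/2}$. We show that it has a pole when $u$ is a primitive ninth root of unity. This will contradict 2.3(a).

At such a point $q$ is also a primitive ninth root of unity. The Gram determinant of the $\alpha_s$ is
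$$\Delta=q^{-7/2}(q+1)(q^6-q^3+1)\neq0,$$
and $\langle\omega_s,\omega_{s'}\rangle=(q^{1/2}+q^{-1/2})/\Delta\ne0$. Since $18$ is a degree of $E_7$, we have $W_S(u)=0$. Moreover $u^{63}+1=2$ and $W_J(u)\ne0$. So the first term of (a) has a pole.

It remains to see that $X_J$ is invertible on $E$ at this point. We prove this for all $I\subset J$ by induction, and may assume that $I$ has type $A_i$, $i\le6$. Since $q^{i+1}\ne1$, the restriction of $E$ to $\mathcal H_I$ is the sum of the reflection module and copies of the index module. On the latter, $X_I=W_I(u)\neq0$. On the former, the rational identity 1.3(a) gives
$$(r^{l(w_I)}T_{w_I})^2=(u^i/q)^{i+1}=u^{-(7-i)(i+1)}.$$
The numbers $(7-i)(i+1)$ are $12,15,16,15,12,7$, and none is divisible by $9$. So 1.2(b) applies. Proposition 2.1 is proved.

## 3. The points $u=q^{1/k}$

**Proposition 3.1.** *If $q=u^k$ with $u>1$ and $k\geq1$ an integer, then $X$ is positive.*

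In 3.2–3.4 we prove this for Weyl groups. The other groups are treated in 3.5.

**3.2.** Let $G$ be a split group over $\mathbf F_2$ with Weyl group $W$. Take $u=2$, $q=2^k$. Then $\mathcal H$ acts on the real functions on the $\mathbf F_q$-points of the flag variety, and $\flat$ is the adjoint.

Let $\chi$ be the characteristic function of the $\mathbf F_2$-points. Each such point is in relative position $w$ with $2^{l(w)}$ such points. Hence $\langle\xi\chi,\chi\rangle=\phi(\xi)\langle\chi,\chi\rangle$ for $\xi\in\mathcal H$. So $X$ is positive for $u=2$.

A continuous family of real symmetric matrices of constant rank has constant signature. It is therefore enough to prove:

(a) *For $q=u^k$ and any real $u>1$, the rank of $X$ on the regular representation of $\mathcal H$ is equal to its rank for indeterminate $u$.*

**3.3.** Let $V$ be the real reflection representation of $W$. The reflecting hyperplanes cut $V$ into faces; the open faces are the chambers. Let $j:U\to V_{\mathbf C}$ be the complement of the complexified hyperplanes.

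We use the theorem of Kapranov and Schechtman [KS, 0.2–0.4]. The category of perverse sheaves $\mathcal F$ on $V_{\mathbf C}$ which are smooth along the strata of the arrangement is equivalent to the category of the following diagrams. To each face $F$ is attached a finite-dimensional space $\mathcal E_F$. For $F'\subset\bar F$ there are maps $\gamma_{F'F}:\mathcal E_{F'}\to\mathcal E_F$ and $\delta_{FF'}:\mathcal E_F\to\mathcal E_{F'}$, each family compatible with composition. With $\psi_{FG}=\gamma_{0G}\delta_{F0}$, the conditions are:

- $\gamma_{F'F}\delta_{FF'}=1$;
- $\psi_{FH}=\psi_{GH}\psi_{FG}$ if $G$ meets a segment from $F$ to $H$;
- $\psi_{FG}$ is invertible if $F,G$ are adjacent faces spanning the same subspace.

The space $\mathcal E_0$ is the only nonzero cohomology group of $\mathcal F$ with supports in $iV$. For chambers $C,D$, the data $\mathcal E_C,\psi_{CD}$ describe the local system $j^*\mathcal F$; for adjacent chambers, $\psi_{CD}$ is the half-monodromy around their common wall. We show:

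(a) *If $\mathcal F$ is the intermediate extension of a local system on $U$, then $\dim\mathcal E_0$ is the rank of the block matrix $(\psi_{CD})$ indexed by the chambers.*

Let $e_F=\delta_{F0}\gamma_{0F}$, an idempotent acting on $\mathcal E_0$. A subspace $\mathcal E'\subset\mathcal E_0$ stable under all the $e_F$ defines a subdiagram $(e_F\mathcal E')$.

Given a face $F$ and a chamber $C$, let $D$ be the chamber entered first by a segment from $F$ to $C$. Then $F\subset\bar D$, and the second condition gives $e_Fe_C=e_De_C$ and $e_Ce_F=e_Ce_D$. Hence $\sum_Ce_C\mathcal E_0$ and $\bigcap_C\ker e_C$ are stable under all the $e_F$.

An intermediate extension has no nonzero subobject or quotient which vanishes on $U$. So these two subspaces are $\mathcal E_0$ and $0$. Thus $(\psi_{CD})$ factors as a surjection $\bigoplus_C\mathcal E_C\to\mathcal E_0$ followed by an injection. This proves (a).

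Choose a rational point $x_F$ in each face $F$. By Verdier duality and the additivity of Euler characteristics with compact support,

(b) $\displaystyle\dim\mathcal E_0=\pm\sum_F(-1)^{\dim F}\chi(i_{x_F}^!\mathcal F)$.

**3.4.** We prove 3.2(a). For $c\in\mathbf C$, consider the $W$-equivariant flat connection
$$\nabla_c=d-\frac c2\sum_{\alpha>0}(2-k+ks_\alpha)\frac{d\alpha}{\alpha}$$
on the trivial bundle over $U$ with fibre $\mathbf C[W]$. It has regular singularities. By [BMR, §4], the generators $\sigma_s$ of its monodromy on $U/W$ satisfy
$$(\sigma_s-u)(\sigma_s+u^{1-k})=0,\qquad u=e^{\pi ic}.$$
We choose the sign of $c$ so that $\sigma_s$ has the orientation of the half-monodromies in 3.3.

For $c\in i\mathbf R$ we have $u>0$. Then $T_s\mapsto r^{-1}\sigma_s$ is a representation of the semisimple algebra $\mathbf C\otimes\mathcal H$ with $q=u^k$. By continuity from $c=0$, it is the regular representation. So the matrix in 3.3(a) for the local system of $\nabla_c$ is equivalent to
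$$Z(u)=\sum_{w}r^{l(w)}T_w\otimes w\quad\text{acting on }\mathcal H\otimes\mathbf R[W].$$
Its entries lie in $\mathbf Z[u,u^{-1}]$.

For any $c$, let $\rho(c)$ be the number $\dim\mathcal E_0$ for the intermediate extension of this local system. By 3.3(b) and the Riemann–Hilbert correspondence, $\rho(c)$ is determined by the derived fibres, at rational points, of the minimal extension of $\nabla_c$ as an algebraic $\mathcal D$-module. The arrangement and the matrices $s_\alpha$ are defined over $\mathbf Q$. Hence $\rho(c)$ does not change when a field automorphism of $\mathbf C$ is applied to $c$. In particular $\rho$ is constant on the transcendental numbers.

Let $u=e^{\pi ic}>1$ with $c\in i\mathbf R$. If $u$ is transcendental, $Z(u)$ has its generic rank. If $u$ is algebraic, then $c$ is transcendental by the Gelfond–Schneider theorem. Choose $c'\in i\mathbf R$ such that both $c'$ and $u'=e^{\pi ic'}$ are transcendental. Then
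$$\operatorname{rank}Z(u)=\rho(c)=\rho(c')=\operatorname{rank}Z(u').$$
So $Z(u)$ has its generic rank for all $u>1$.

Splitting off the unit representation of $W$ gives $Z(u)=X\oplus Z'(u)$. Neither summand can exceed its generic rank, so both attain it. This proves 3.2(a).

**3.5.** For $k=1$, $\phi$ is the character of the index module, so $X$ is positive.

For $k=2$, let $M$ be the module of [LV], [L2] for the real parameter $u>1$. Its basis $(a_w)$ is indexed by the $w\in W$ with $w^2=1$. Make this basis orthogonal, with
$$\langle a_w,a_w\rangle=u^{l(w)}\Big(\frac{u-1}{u+1}\Big)^{\kappa(w)},$$
where $\kappa(w)$ is the multiplicity of the eigenvalue $-1$ of $w$ on $V$. The formulas for $T_sa_w$ in [L1, 0.4] show that each $T_s$ is self-adjoint. The coefficient of $a_1$ in $T_wa_1$ is $u^{l(w)}$; see [L3, 1.7]. So $(\xi,\eta)=\langle\xi a_1,\eta a_1\rangle$, and $X$ is positive.

Finally, an irreducible $W$ which is not a Weyl group has $\nu\le3$. For such $W$, the values $k\ge3$ are covered by 1.4. Proposition 3.1 is proved.

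## 4. Proof of Theorem 0.4

**4.1.** Now $W$ is arbitrary. Let $\Sigma$ be its Davis complex, with the CAT(0) metric $d$ of Moussong, and let $K$ be the fundamental chamber. We use the following facts; see [Da].

The group $W$ acts properly by isometries. The wall of a reflection divides $\Sigma$ into two closed convex half-spaces, which the reflection exchanges. The walls form a locally finite family. Each chamber $wK$ is compact and is the intersection of the half-spaces containing it. For $x\in\Sigma$, the set $R_x=\{w;\ x\in wK\}$ is a coset $yW_I$ with $I$ spherical. We always take $y$ shortest in this coset.

Any $w\in W$ can be written as $w=yzg$, with $z\in W_I$ and $g$ shortest in $W_Ig$. We call $yz$ the *gate* of $w$ in $R_x$. No wall through $x$ separates $wK$ from $yzK$.

Fix a point $p\in K$ with trivial stabilizer. Put $f(w)=d(p,wK)$, and let $x(w)$ be the unique point of $wK$ nearest to $p$. Each set $\{w;\ f(w)\le c\}$ is finite. If $w\in R_x$, then $f(w)\le d(p,x)$, with equality if and only if $x(w)=x$. We show:

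(a) *If $w'\le w$ in the Bruhat order, then $f(w')\le f(w)$.*

(b) *If $w\notin R_x$ and $f(w)\le d(p,x)$, then the gate $yz$ of $w$ in $R_x$ satisfies $f(yz)<d(p,x)$.*

For (a), we may assume that $w'=tw<w$ with $t$ a reflection. The geodesic from $p$ to $x(w)$ meets the wall of $t$. Reflecting its last part gives a path of the same length from $p$ to $w'K$.

For (b), note that $x(w)\ne x$. By the CAT(0) inequality, the interior points of the geodesic $[x,x(w)]$ are strictly closer to $p$ than $x$ is. Consider a half-space containing $yzK$. If its wall passes through $x$, it contains $wK$ and hence the whole geodesic. The intersection of the other such half-spaces is a neighbourhood of $x$. So an initial segment of the geodesic lies in $yzK$. This proves (b).

**4.2.** Let $\eta\in\mathcal H_I$ and $z\in W_I$, and let $g$ be shortest in $W_Ig$. Since $\phi(T_w)=u^{l(w)}$, we have

(a) $(T_{zg},\eta)=u^{l(g)}(T_z,\eta)$.

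Let $x\in\Sigma$, with $R_x=yW_I$. Let $U_x\subset\mathcal H_I$ be the span of the $T_z$ with $f(yz)<d(p,x)$. We show:

(b) *Let $\eta\in\mathcal H_I$ be orthogonal to $U_x$, and let $f(w)\le d(p,x)$. Then $(T_w,T_y\eta)$ equals $q^{l(y)}(T_z,\eta)$ if $w=yz\in R_x$, and equals $0$ if $w\notin R_x$.*

We have $(T_w,T_y\eta)=(T_{y^{-1}}T_w,\eta)$. Expanding along a reduced expression of $w$ gives
$$T_{y^{-1}}T_w=\sum_{w'\le w}c_{w'}T_{y^{-1}w'}.$$
By (a) and 4.1(a),(b), the terms with $w'\notin R_x$ are orthogonal to $\eta$. For $w'=yz\in R_x$,
$$c_{w'}=q^{-l(z)}\tau(T_{z^{-1}}T_{y^{-1}}T_w)=q^{l(y)}\delta_{w,yz}.$$
This proves (b).

**Proposition 4.3.** *Assume that $X_I$ is positive for all spherical $I$. Then $X$ is positive. The radical of $(\,,)$ is the left ideal generated by the radicals of its restrictions to these $\mathcal H_I$.*

Given $w\in W$, put $x=x(w)$, $R_x=yW_I$ and $w=yz$. The form is semidefinite on $\mathcal H_I$, so we can find $\eta_w\in T_z+U_x$ orthogonal to $U_x$. Set $b_w=T_y\eta_w$. Then $b_w-T_w$ is a combination of elements $T_{w'}$ with $f(w')<f(w)$. Hence $(b_w)$ is a basis of $\mathcal H$.

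For $f(w')\le f(w)$, 4.2(b) gives
$$(b_{w'},b_w)=\begin{cases}q^{l(y)}(\eta_{w'},\eta_w)&\text{if }x(w')=x(w),\\ 0&\text{otherwise.}\end{cases}$$
So the form is an orthogonal sum of finite-dimensional semidefinite blocks, one for each point $x(w)$. Its radical is spanned by elements $T_y\eta$ with $\eta\in\mathcal H_I$ and $(\eta,\eta)=0$. Such an $\eta$ lies in the radical of $\mathcal H_I$. Conversely, the radical of $\mathcal H_I$ lies in that of $\mathcal H$ by 4.2(a). The proposition follows.

**4.4.** We prove Theorem 0.4. If $u$ is as in the theorem, then each $X_I$ with $I$ spherical is positive, by 1.4 and 3.1. So $X$ is positive by 4.3.

Conversely, suppose that each $X_I$ with $I$ spherical is positive; this holds if $X$ is positive. For $I=\{s\}$, the eigenvalues of $X_I$ are $1+u$ and $1-u/q$. Hence $-1\le u\le q$.

Let $2\le j\le\nu$. Then $W$ has a finite irreducible parabolic subgroup of rank $j$ which is not deficient. Indeed, a group of type $D$, $E$ or $H_4$ contains one of type $A_j$ for each $j$ less than its rank, and the other finite irreducible types have no deficient parabolic subgroups. By 2.1, $u\notin(q^{1/j},q^{1/(j-1)})$. The theorem is proved.

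**4.5.** We prove Corollary 0.5. On a spherical residue of type $I$, the kernel is the matrix of $X_I$ in a faithful representation of $\mathcal H_I$ for which $\flat$ is the adjoint. So the kernel is semidefinite on this residue if and only if $X_I$ is positive. By 4.4, the condition on $u$ is necessary.

Suppose that it holds. Write $(\,,)$ for the form which the kernel defines on the span of the chambers. The Davis realization of $\mathcal B$ is CAT(0), and its apartments are convex copies of $\Sigma$; see [Da, Ch. 18]. Fix a point $p$ lying in exactly one chamber. Define $f(C)$ and $x(C)$ as in 4.1, and let $R_x$ be the residue of chambers containing $x$.

Let $D\notin R_x$ satisfy $f(D)\le d(p,x)$, and let $D'$ be its gate in $R_x$. The proof of 4.1(b), applied in an apartment containing $D$ and $D'$, gives $f(D')<d(p,x)$. For $\eta$ in the span of $R_x$, the gate property gives
$$(D,\eta)=r^{\,\mathrm{dist}(D,D')}(D',\eta).$$

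For each chamber $C$, put $x=x(C)$ and let $U_x$ be the span of the $C'\in R_x$ with $f(C')<d(p,x)$. Choose $b_C\in C+U_x$ orthogonal to $U_x$. As in 4.3, the $b_C$ form a basis, and $(b_C,b_D)=0$ if $x(C)\neq x(D)$. Each block lies in the span of one spherical residue, hence is semidefinite. The corollary is proved.

## 5. Proof of Theorem 0.7

**5.1.** Embed $\mathbf Q(u)$ in $\mathbf R$ by sending $u$ to a transcendental number $>1$. The annihilators of $X$ and of the $X_I$ are the radicals of the corresponding forms, and they commute with this extension of scalars. So the first assertion of 0.7(a) follows from 3.1 and 4.3.

If $k>\nu$, each $X_I$ with $I$ spherical is definite by 1.4. So the annihilator is zero.

If $2\le k\le\nu$, choose a finite irreducible $W_I$ of rank $k$ which is not deficient, as in 4.4. Fix $q$ and let $u$ vary. By 1.4 and 2.1, $X_I$ is definite just below $q^{1/k}$ and is not positive just above it. Hence $X_I$ is singular at $u=q^{1/k}$. For $k=1$ the same holds with $I=\{s\}$. This proves 0.7(a).

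**5.2.** Let $I$ be spherical. For $w\in W_I$ we have $\overline{T_w}=T_{ww_I}T_{w_I}^{-1}$. Also $\bar r=r^{-1}$. Hence
$$\overline{X_I}=r^{-l(w_I)}X_IT_{w_I}^{-1}.$$
So the left annihilator of $X_I$ is stable under the bar involution. By 0.7(a), the annihilator of $X$ is stable too. This proves 0.7(b).

Finally, 0.7(c) is 3.2(a).
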